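\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{setspace}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\T{\mathbf{T}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\N{\mathbf{N}}
\def\eps{\varepsilon}
\def\err{\mathrm{err}}

\numberwithin{equation}{section}

\begin{document}

\title{A power saving for sum-free subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\onehalfspace

\begin{abstract}
We construct sets of $n$ positive integers with no sum-free subset larger than $n/3+n^{1-c}$, and, for each $k\geq 3$, sets with no $k$-sum-free subset larger than $n/(k+1)+n^{1-c/\log\log n}$. The elements have polynomial size. Among sets with this property the second bound is best possible, up to the value of $c$, whenever $k+1$ does not divide $24$.
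\end{abstract}
\maketitle

\section{Introduction}

Fix $k\geq2$, and call a set \emph{$k$-sum-free} if it contains no solution to $x_1+\cdots+x_k=z$. Write $\T=\R/\Z$, and call $\zeta\in\T$ a \emph{centre} if $(k-1)\zeta=1/2$. The open arc of length $1/(k+1)$ around a centre is $k$-sum-free, and therefore so is its preimage under any rotation $x\mapsto\theta x$. By choosing $\theta$ at random, Erd\H{o}s~\cite{erdos} found in every set of $n$ positive integers a $k$-sum-free subset of size at least $n/(k+1)$. Eberhard~\cite{eberhard} proved that in a multiplicative F{\o}lner set one cannot do better than $n/(k+1)+o(n)$.

Our main theorem bounds the term $o(n)$. For $c>0$ put
\[
	\eps_c(N)=\begin{cases}N^{-c}&\text{if }k=2,\\ N^{-c/\log\log N}&\text{if }k\geq3.\end{cases}
\]

\begin{maintheorem}\label{thm:main}
There is $c=c(k)>0$ such that for every large $n$ there is a set of $n$ positive integers, all at most $n^{11/10}$, in which every subset of size greater than
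\[
	\frac{n}{k+1}+\eps_c(n)\,n
\]
contains distinct elements $x_1,\dots,x_k,z$ with $x_1+\cdots+x_k=z$.
\end{maintheorem}

The same rate holds in Eberhard's theorem itself.

\begin{maintheorem}\label{thm:folner}
There is $c=c(k)>0$ such that the following holds for large $N$. If $F\subset\N$ is finite and $|(a\cdot F)\triangle F|\leq\delta|F|$ for all $a\leq N$, then every $k$-sum-free subset of $F$ has size at most $(1/(k+1)+\delta+\eps_c(N))|F|$.
\end{maintheorem}

For most $k$ the factor $\log\log n$ in Theorem~\ref{thm:main} is necessary.

\begin{maintheorem}\label{thm:lower}
Suppose $k+1$ does not divide $24$. There is $C=C(k)$ such that, for large $N$, every $A\subset\{1,\dots,N\}$ has a $k$-sum-free subset of size at least $(1/(k+1)+N^{-C/\log\log N})|A|$.
\end{maintheorem}

Thus for these $k$ the least possible excess over $n/(k+1)$, among sets of $n$ integers of polynomial size, is $n^{1-\Theta(1/\log\log n)}$.

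We first deduce Theorems~\ref{thm:main} and~\ref{thm:folner} from a statement about measures, and then prove that statement in three steps. Section~\ref{sec:limit} shows by a compactness argument that a nearly extremal, evenly distributed set lies close to one of Erd\H{o}s's sets. Section~\ref{sec:rotations} constructs a measure which gives small mass to all sets of this kind at once. This is where the rate is decided. Section~\ref{sec:assembly} shows that any departure from Erd\H{o}s's sets costs a proportional amount of density, and puts the pieces together. Theorem~\ref{thm:lower} is proved independently in Section~\ref{sec:lower}.

The bound $n/3+o(n)$ for $k=2$ is due to Eberhard, Green and Manners~\cite{EGM}. The best previous rate is the recent bound $n/3+O(n/\log n)$ of Zhang~\cite{zhang}. For $k\geq3$ the only rate we know of is the very weak one implicit in~\cite{eberhard}, which rests on Szemer\'edi's theorem. Jing and Wu~\cite{jingwu} extended the qualitative theorem to $(k,\ell)$-sum-free sets, and obtained the version with distinct summands for $k\leq 2\ell+1$. In the other direction, for $k=2$, Bedert~\cite{bedert} proved that the excess is always $\gg\log\log n$, and Han and Zhong~\cite{hanzhong} raised this to $\sqrt{\log n}$.

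Several ingredients come from these papers. Placing extra weight on small, highly divisible integers, with geometrically decaying weights, and applying Kneser's inequality fibre by fibre, are ideas of~\cite{EGM}. Zhang~\cite{zhang} uses a stability theorem at fixed accuracy to find a rotation, refines it by counting, and converts weights to sets with containers, and we do the same. Disjoint translates by sums of small elements go back to {\L}uczak and Schoen~\cite{luczakschoen}, and the multiplicative structure of the middle third was exploited by Bourgain~\cite{bourgain}. The main new ingredient is the measure of Section~\ref{sec:rotations}. It replaces the single modulus $\operatorname{lcm}(1,\dots,O(1/\eps))$ of~\cite{zhang}, which is exponentially large, by a random modulus.

Throughout, $s=k+1$, $h=1/(2s)$, $[N]=\{1,\dots,\lfloor N\rfloor\}$, $e(t)=e^{2\pi it}$, and $\|\cdot\|$ is the distance to $0$ in $\T$. A \emph{solution} in $A$ is a tuple $(x_1,\dots,x_k,z)\in A^{k+1}$ with $x_1+\cdots+x_k=z$. Constants implied by $O$ and $\ll$ depend only on $k$. We write $\err$ for any quantity bounded by $\eps_c(N)$ for large $N$. Here $c>0$, and the meaning of ``large'', may depend on auxiliary parameters, all of which are eventually fixed in terms of $k$.

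\section{Deduction of Theorems~\ref{thm:main} and~\ref{thm:folner} from a weighted theorem}

\begin{theorem}\label{thm:weighted}
For large $N$ there is a probability measure $\mu$ on $[N]$, with $\mu(\{x\})\leq N^{-49/50}$ for all $x$, such that $\mu(A)\leq 1/s+\err$ whenever $A\subset[N]$ contains at most $N^{k-1/4}$ solutions.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:folner}]
We argue as in~\cite{eberhard}. Let $S\subset F$ be $k$-sum-free, and choose $x\in F$ uniformly. The set $A_x=\{a\in[N]:ax\in S\}$ is $k$-sum-free, and $\P(a\in A_x)\geq|S|/|F|-\delta$ for each $a\in[N]$. Hence $|S|/|F|-\delta\leq\E\mu(A_x)\leq1/s+\err$.
\end{proof}

For Theorem~\ref{thm:main} we need the container theorem of Saxton and Thomason~\cite[Corollary 3.6]{ST}, in the following form. Consider an $s$-uniform hypergraph on $N$ vertices with average degree $D$, in which every $j$ vertices lie in at most $D_j$ edges. Let $0<\tau,\delta<1/2$, and suppose that $\sum_{j=2}^sD_j/(D\tau^{j-1})$ is at most a sufficiently small multiple of $\delta$. Then there is a family $\mathcal C$ of vertex sets, each spanning at most a proportion $\delta$ of the edges, such that every independent set lies in a member of $\mathcal C$, and $\log|\mathcal C|\ll N\tau\log(1/\tau)\log(1/\delta)$.

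\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=\lfloor n^{11/10}\rfloor$, and take as edges the solutions in $[N]$ with distinct entries. Then $D\gg N^{k-1}$, $D_j\ll N^{k-j}$ for $j\leq k$, and $D_s=1$. With $\tau=N^{-1/4}$ the sum above is $O(N^{-1/2})$, so we may take $\delta=N^{-1/3}$. Only $O(N^{k-1})$ solutions have a repeated entry, so each $U\in\mathcal C$ contains at most $N^{k-1/4}$ solutions. Also $\log|\mathcal C|\ll N^{3/4}\log^2N$.

Form $W\subset[N]$ by including each $x$ independently with probability $(n+N^{9/10})\mu(\{x\})\leq1$. By Hoeffding's inequality, each of the events $|W|<n$ and
\[
	|W\cap U|>(n+N^{9/10})\mu(U)+N^{9/10}\qquad(U\in\mathcal C)
\]
has probability at most $\exp(-2N^{4/5})$. Choose $W$ so that none of them occurs. Since $N^{9/10}\leq n^{99/100}$, any $n$ elements of $W$ form a set of the required kind.
\end{proof}

\section{Two infinitary arguments}\label{sec:limit}

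Call a progression in $[M]$ \emph{$m$-large} if it has common difference at most $m$ and length at least $M/m$. In this section we prove the following two propositions.

\begin{proposition}\label{prop:stability}
For every $\eta>0$ there is $m$ with the following property. Let $M\geq m$, and suppose $A\subset[M]$ has density at least $1/s-1/m$ in $[M]$ and at most $1/s+1/m$ in every $m$-large progression. Suppose no element lies in more than $M^{k-1}/m$ solutions in $A$. Then there are $\theta\in\T$ and a centre $\zeta$ such that $\|\theta x-\zeta\|\leq h+\eta$ for all $x\in A$.
\end{proposition}

\begin{proposition}\label{prop:deficiency}
For all $\delta>0$ and $R\geq k$ there is $m$ with the following property. Let $M\geq m$, and suppose $P\subset[M]$ has density $\alpha\geq1/s+\delta$ in $[M]$ and at most $\alpha+1/m$ in every $m$-large progression. Suppose $B\subset[T]$ has density at least $1/s-\delta/k$, where $T$ is an integer with $M/R\leq T\leq M/k$. Then $x+y_1+\cdots+y_{k-1}\in P$ for at least $M^k/m$ tuples $(x,y_1,\dots,y_{k-1})\in P\times B^{k-1}$.
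\end{proposition}

Both rest on Kneser's inequality and its case of equality~\cite{kneser}.

\begin{lemma}\label{lem:kneser}
Let $G$ be a compact connected abelian group with Haar probability measure $|\cdot|$. Let $S_0,\dots,S_k\subset G$ have positive measure, and suppose that $g_1+\cdots+g_k\notin S_0$ for almost all $(g_1,\dots,g_k)\in S_1\times\cdots\times S_k$. Then $\sum|S_i|\leq1$. If $|S_i|=1/s$ for all $i$, then up to null sets $S_i=\{g:\|\chi(g)-\phi_i\|\leq h\}$, where $\chi:G\to\T$ is a nonzero continuous homomorphism and $\phi_0=\phi_1+\cdots+\phi_k+1/2$.
\end{lemma}
\begin{proof}
For sets $S,S'$ of positive measure write $S\oplus S'=\{1_S*1_{S'}>0\}$. By Tao~\cite[Corollary 1.2]{tao} we have $|S\oplus S'|\geq\min(1,|S|+|S'|)$. If $|S\oplus S'|=|S|+|S'|<1$, then by~\cite[Theorem 1.5]{tao} the sets $S,S'$ are arbitrarily close in measure to preimages of arcs under a common nonzero homomorphism to $\T$. Only finitely many Fourier coefficients of $1_S$ exceed a given positive bound, so we may pass to the limit, and $S,S'$ equal such preimages up to null sets. The preimage of a proper arc determines the homomorphism up to sign. Now apply these facts to each step of $S_1\oplus\cdots\oplus S_k$, which is disjoint from $S_0$ up to a null set.
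\end{proof}

We use a limit object of the kind introduced by Szegedy~\cite{szegedy}. Let $M_n\to\infty$, let $p_n\sim2kM_n$ be primes, and take all limits along a fixed nonprincipal ultrafilter. The ultraproduct of the fields $\Z/p_n\Z$ has characteristic zero. For an element $\gamma=(\gamma_n)$ of it, and sets $A_n\subset[M_n]$, put
\[
	\hat f(\gamma)=\lim_n\frac1{p_n}\sum_{x\in A_n}e(-\gamma_nx/p_n).
\]
By Parseval, $\sum|\hat f(\gamma)|^2\leq1$. Given one or two sequences of sets, choose a countable $\Q$-subspace $\Gamma$ of the ultraproduct containing $1$ and the supports of the corresponding $\hat f$. Write $\Gamma=\Q\oplus\Gamma'$. Its dual is $\Sigma\times G$, where $\Sigma$ is the dual of $\Q$ and $G$ is compact and connected. The \emph{limit} of $(A_n)$ is the function $f\in L^2(\Sigma\times G)$ with Fourier coefficients $\hat f$. It has two properties.

First, for $\gamma^1,\dots,\gamma^d\in\Gamma$ and continuous $F$ on $\T^d$,
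\begin{equation}\label{eq:weak}
	\lim_n\frac1{p_n}\sum_{x\in A_n}F(\gamma^1_nx/p_n,\dots,\gamma^d_nx/p_n)=\int f\cdot F(\gamma^1,\dots,\gamma^d),
\end{equation}
since this is true for trigonometric polynomials. The same holds with $\Z/p_n\Z$ in place of $A_n$ and $1$ in place of $f$. It follows that $0\leq f\leq1$, and that~\eqref{eq:weak} extends to bounded $F$ which are continuous almost everywhere with respect to the law of $(\gamma^1,\dots,\gamma^d)$.

Second, if $A_n^0,\dots,A_n^k$ have limits $f^0,\dots,f^k$, then $p_n^{-k}$ times the number of tuples in $A_n^1\times\cdots\times A_n^k$ with sum in $A_n^0$ tends to
\[
	\int f^1(u_1)\cdots f^k(u_k)f^0(u_1+\cdots+u_k)\,du_1\cdots du_k.
\]
Indeed, in the Fourier expansion of the count, the frequencies at which the coefficient of $A_n^0$ is less than $\delta$ contribute at most $\delta$, by Parseval, and there are at most $\delta^{-2}$ other frequencies.

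Identify $\Sigma$ with $(\R\times\widehat\Z)/\{(j,-j):j\in\Z\}$, so that $1/q\in\Q$ acts by $(t,z)\mapsto(t+z)/q$. On $\Z/p_n\Z$ the frequency $1/q$ acts by $x\mapsto(x/p_n+v_nx)/q$, where $v_np_n\equiv-1\pmod q$. So $x$ plays the role of the point $(x/p_n,v_nx)$. By~\eqref{eq:weak}, $f$ vanishes outside $\Omega\times G$, where $\Omega=(0,1/2k)\times\widehat\Z$. For $x\in\Omega$ let $t(x)$ be its real coordinate, and put
\[
	\bar f(x)=\int_Gf(x,g)\,dg,\qquad S_f(x)=\{g:f(x,g)>0\},
\]
so that $\bar f(x)\leq|S_f(x)|$. The mean of $\bar f$ over a box $(t_1,t_2)\times(z+q\widehat\Z)$ in $\Omega$ is the limiting density of $A_n$ in a progression of difference $q$ and length $\sim(t_2-t_1)p_n/q$. Hence if $A_n$ has density at most $\alpha+o(1)$ in every $n$-large progression, and density tending to $\alpha$ in $[M_n]$, then $\bar f=\alpha$ almost everywhere on $\Omega$.

\begin{proof}[Proof of Proposition~\ref{prop:deficiency}]
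Suppose there is a counterexample for every $m=n$. Let $f$ and $f'$ be the limits of the sets $P$ and $B$, and let $\alpha$ now denote the limiting density of $P$. Then $\bar f=\alpha$ on $\Omega$, and $\bar f'\geq1/s-\delta/k$ on a set of positive measure in $\{t<1/2k^2\}$. Take $y_1,\dots,y_{k-1}$ from this set, and take $x$ with $t(x)<1/2k^2$, so that $x+\sum y_i\in\Omega$. The limiting count is zero, so for almost all such choices Lemma~\ref{lem:kneser} applies to $S_f(x+\sum y_i)$, $S_f(x)$ and the sets $S_{f'}(y_i)$. It gives $2\alpha+(k-1)(1/s-\delta/k)\leq1$, but the left side exceeds $1+\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stability}]
Let $f$ be the limit of a sequence of counterexamples $A_n\subset[M_n]$ with $m=n$. Then $\bar f=1/s$ on $\Omega$, and the limiting count of solutions is zero. Apply Lemma~\ref{lem:kneser} to the fibres over almost every tuple $x_1,\dots,x_k\in\Omega$ with sum in $\Omega$. Its first part gives $|S_f(x)|=1/s$ almost everywhere, so $f$ is an indicator function. Its second part gives $S_f(x)=\{g:\|\chi(g)-\phi(x)\|\leq h\}$. We may take $\chi$ independent of $x$, since any two points of $\Omega$ can be paired with a common third point having small $t$.

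The function $\Phi=e(\phi)$ is measurable, being a normalized Fourier coefficient of the fibre, and almost everywhere
\[
	\Phi(x_1+\cdots+x_k)=-\Phi(x_1)\cdots\Phi(x_k).
\]
Solving for $\Phi(x_1)$, and averaging over $x_2,\dots,x_k$ with small $t$, expresses $\Phi$ locally as a convolution of bounded functions. So we may assume that $\Phi$ is continuous and that the equation holds everywhere. Then $\Phi(x+v)\Phi(x')=\Phi(x)\Phi(x'+v)$ whenever $t(x)+t(x')+t(v)<1/2k$. Thus $\Phi(x+v)/\Phi(x)$ is independent of $x$, and is continuous and multiplicative in $v\in\Omega$. It is therefore the restriction of a character of $\R\times\widehat\Z$. Hence $\phi(t,z)=\zeta+\lambda t+\beta z$ for some $\zeta\in\T$, $\lambda\in\R$ and $\beta\in\Q/\Z$, and the equation shows that $\zeta$ is a centre.

Regard $\chi$ as an element $(\chi_n)$ of $\Gamma'$. Let $\theta_n=(\chi_n-\lambda)/p_n-\beta v_n$, with $v_n$ defined modulo the denominator of $\beta$, and put $u(x)=\theta_nx-\zeta$. By~\eqref{eq:weak}, the points $(x/M_n,u(x))$ with $x\in[M_n]$ become equidistributed in $[0,1]\times\T$, and $A_n$ differs from $A_n'=\{x\in[M_n]:\|u(x)\|<h\}$ in $o(M_n)$ elements.

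By assumption there is $a\in A_n$ with $\|u(a)\|>h+\eta$, that is, $\|u(a)+1/2\|<kh-\eta$. Consider $x_2,\dots,x_k\leq M_n/2k$. Put $x=a+\sum x_i$ if $a\leq M_n/2$, and $x=a-\sum x_i$ otherwise. Then $x\in[M_n]$ and $u(x)=u(a)+1/2\pm\sum u(x_i)$. By equidistribution, for a proportion of tuples bounded below in terms of $k$ and $\eta$, all of $x,x_2,\dots,x_k$ lie in $A_n'$. All but $o(M_n^{k-1})$ of these tuples give solutions in $A_n$ containing $a$. This is a contradiction.
\end{proof}

\section{A measure adapted to rotations}\label{sec:rotations}

From now on $N$ is large, $H=N^{1/200k}$, and $L$ is an integer with $N/H^3\leq L\leq N/H^2$. Call $A\subset[N]$ \emph{clean} if no element lies in more than $N^{k-9/8}$ solutions in $A$. Let $\nu_{d,T}$ be the uniform probability measure on the multiples of $d$ in $[T]$. We only use it when $d\leq H$ and $N/H^4\leq T\leq N$, so its atoms are at most $2H^5/N$.

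Given $\theta\in\T$, use Dirichlet's theorem to write $\theta=b/q+\xi$ with $(b,q)=1$, $q\leq\sqrt N$ and $|\xi|\leq1/(q\sqrt N)$. Put
\[
	\Delta=\frac1{q\max(1,|\xi|L)},\qquad r=r(d)=\frac q{(q,d)}.
\]

\begin{lemma}\label{lem:equi}
For every arc $J\subset\T$,
\[
	\nu_{d,T}\{x:\theta x\in J\}=\frac1T\int_0^T\frac1r\#\{j\bmod r:j/r+\xi t\in J\}\,dt+O(1/H).
\]
This differs from $|J|$ by at most $1/(r\max(1,|\xi|T))+O(1/H)$.
\end{lemma}
\begin{proof}
The multiples of $d$ fall into $r$ classes modulo $dr$, on which $bx/q$ takes the $r$ values $j/r$. For each $j$ the set of $t\in[0,T]$ with $j/r+\xi t\in J$ consists of $O(1+|\xi|T)$ intervals. So replacing the count by an integral changes it by $O(r+r|\xi|T)=O(\sqrt N)$, while $T/d\geq N/H^5$. For the second claim, the integrand is within $1/r$ of $|J|$, and as a function of $\xi t$ it has period $1/r$ and mean $|J|$.
\end{proof}

Put $\eta_*=1/4k^2$ and $w=1/2k^2$. Every centre satisfies $\|\zeta\|\geq1/(2k-2)$, so
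\begin{equation}\label{eq:gap}
	\|\theta x-\zeta\|\leq h+\eta_*\quad\Longrightarrow\quad\|\theta x\|>w.
\end{equation}

\begin{proposition}\label{prop:omega}
Let $K\geq1$ be fixed. For each $L$ there is a probability measure $\omega_L$, an average of measures $\nu_{d,T}$ with $d\leq H$ and $L/H\leq T\leq L$, with the following property. Suppose that $A$ is clean, $\zeta$ is a centre, $0\leq\eta\leq\eta_*$, and $\|\theta x-\zeta\|\leq h+\eta$ for all $x\in A\cap[L]$. Then
\[
	\omega_L(A)\leq\frac1s+O(\eta)-c_0\min(\Delta^{2/3},K\Delta)+\err,
\]
where $c_0>0$ and the implied constant do not depend on $K$.
\end{proposition}

Since $\Delta\leq1/q$, it is enough to find a quantity $\eps$ of size $\err$ such that
\begin{equation}\label{eq:goal}
	\omega_L(A)\leq\frac1s+O(\eta)-1_{\Delta\geq\eps}\,\frac{c_0\min(q^{1/3},K)}q+\err.
\end{equation}

We use a random modulus. Let $\rho$ be completely multiplicative, with $0\leq\rho(p)<1$ for all primes $p$ and $\rho(p)=0$ for $p>y$. Let $d$ be the random integer with $\P(d=a)$ proportional to $\rho(a)$. The exponents of the primes in $d$ are independent geometric variables. We have $\P(a\mid d)=\rho(a)$, and conditionally on $a\mid d$ the quotient $d/a$ has the law of $d$. Also
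\[
	\E\log d=\sum_p\frac{\rho(p)\log p}{1-\rho(p)}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:omega} for $k\geq3$]
Let $\kappa\leq1/K$ be a small constant, and let $X=c_1\kappa\log H$ for a small absolute constant $c_1$. Put $Y=X/\log X$, $y=e^Y$, $\sigma=\kappa/\log X$ and $\eps=y^{-\kappa/2}$. Define
\[
	\rho(p)=p^{-\sigma}\quad(p\leq X),\qquad\rho(p)=\frac Y{\kappa p\log(ep/X)}\quad(X<p\leq y).
\]
For $X<p\leq y$ we have $\rho(p)\leq X/ep\leq p^{-\sigma}$ and $p\rho(p)\geq1/\kappa$. By the estimates of Chebyshev and Mertens,
\[
	\E\log d\ll\sum_{p\leq X}\frac1\sigma+\frac Y\kappa\sum_{1\leq j\leq Y}\frac1j\ll\frac X\kappa,
\]
where we have grouped the larger primes according to $e^{j-1}X<p\leq e^jX$. Choose $c_1$ so that $\E\log d\leq\frac14\log H$. Then $\P(d\leq\sqrt H)\geq1/2$.

Let $T=(L/y)U^{1/\kappa}$, where $U$ is uniform on $[0,1]$ and independent of $d$. Let $\omega_L$ be the average of $\nu_{d,T}$ conditional on the event $\mathcal G=\{d\leq H,\ T\geq L/y^2\}$, which has probability at least $1/2$. On $\mathcal G$, Lemma~\ref{lem:equi} and~\eqref{eq:gap} give $\nu_{d,T}(A)\leq1/s+2\eta+D+O(1/H)$, where
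\[
	D=\begin{cases}-1/s&\text{if }r=1\text{ and }|\xi|T\leq w,\\ 1/(r\max(1,|\xi|T))&\text{otherwise.}\end{cases}
\]

We first estimate $\E(1/r)$. If $q$ has a prime factor greater than $y$, then $r>y$ always. Otherwise, summing a geometric series at each prime gives
\[
	\E(1/r)\leq\rho(q)\prod_{p\mid q}(1+g_p),\qquad g_p=\frac{1-\rho(p)}{p\rho(p)-1}.
\]
For $p\leq X$ we have $g_p\ll\sigma\log p/p$, and the sum of these terms is $O(\kappa)$. For $p>X$ we have $g_p\leq2\kappa\log(ep/X)/Y$. Let $\tau$ be the sum of $\log(ep/X)$ over the primes $p>X$ dividing $q$. Then
\[
	\sum_{p\mid q}g_p\leq O(\kappa)+2\kappa\tau/Y,\qquad\rho(q)\leq\min(e^{-\tau},q^{-\sigma}).
\]
If $\tau>Y$ then $\E(1/r)\ll y^{-1/2}$. If $\tau\leq Y$ and $q>\sqrt H$ then $\E(1/r)\ll H^{-\sigma/2}\leq\eps$. In all three cases considered so far we have $q>1/\eps$ and $\E(1/r)\ll\eps$, so~\eqref{eq:goal} holds.

We may therefore assume that $q\leq\sqrt H$ and $\sum_{p\mid q}g_p\ll\kappa$. Then
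\[
	\E(1_{r>1}/r)\ll\kappa\rho(q),\qquad\P(r=1,\ d\leq H)\geq\rho(q)/2.
\]
Let $P_0=\P(|\xi|T\leq w)$. The density of $T$ is proportional to $T^{\kappa-1}$, so integration gives $\E(1_{|\xi|T>w}/|\xi|T)\ll\kappa P_0$, and hence also $\E(1/\max(1,|\xi|T))\ll P_0$. As $\P(T<L/y^2)=y^{-\kappa}$, for small $\kappa$ we obtain
\[
	\E(D1_{\mathcal G})\leq\rho(q)P_0\Big(-\frac1{2s}+O(\kappa)\Big)+y^{-\kappa}\leq-\frac{\rho(q)P_0}{4s}+y^{-\kappa}.
\]
If $\Delta\geq\eps$ then $|\xi|T\leq1/(\eps y)\leq w$, so $P_0=1$. Finally $q\rho(q)\geq\min(\sqrt q,1/\kappa)$, because $p\rho(p)\geq\min(\sqrt p,1/\kappa)$ for each $p\leq y$. This proves~\eqref{eq:goal}.
\end{proof}

The proof just given bounds every deviation from $1/s$ by its absolute value. For $k=2$ we can keep track of signs. Let $\chi$ be the nonprincipal Dirichlet character modulo $3$, and let $\varphi=1_{(1/3,2/3)}-1/3$ on $\T$.

\begin{lemma}\label{lem:signed}
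Let $k=2$, and let $A$, $\theta$ and $\eta$ be as in Proposition~\ref{prop:omega}. For $T\leq L$,
\[
	\nu_{d,T}(A)\leq\frac13+\frac{\chi(r)}r\cdot\frac1T\int_0^T\varphi(r\xi t)\,dt+O(\eta+1/H).
\]
\end{lemma}
\begin{proof}
If $\eta\geq1/6r$ this follows from the second part of Lemma~\ref{lem:equi}. Suppose next that $|\xi|T\geq1/6r$. Considering $r$ modulo $3$, we find for almost all $v$ that
\[
	\#\{j\bmod r:j/r+v\in(1/3,2/3)\}=r/3+\chi(r)\varphi(rv).
\]
So Lemma~\ref{lem:equi} gives the main term. Each of the two adjoining arcs of length $\eta$ contributes at most $7\eta+O(1/H)$, because $[0,T]$ is at least a sixth of a period of the integrand.

There remains the case $\eta,|\xi|T<1/6r$. Here $\varphi(r\xi t)=-1/3$ throughout, and every multiple $x\leq T$ of $d$ which lies in $A$ has $bx/q\in[1/3,2/3]$. If $3\nmid r$ this allows $(r-\chi(r))/3$ classes, as required.

If $3\mid r$, the interior of the arc accounts for $r/3-1$ classes. The endpoints account for the multiples of $a=dr/3$ which are not multiples of $3a$. Let $B$ be the set of these in $A\cap[T]$. We may assume $B$ is nonempty, and we put $x_0=\min B$. Every element of $B$ is $\pm x_0$ modulo $3a$. If $x\in B$ satisfies $x\equiv-x_0$ and $x\geq2x_0$, then $x-x_0\equiv x_0$. Since $A$ is clean, $x-x_0\notin B$ with at most $N^{7/8}$ exceptions. Hence
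\[
	|B|\leq\frac{T-x_0}{3a}+\frac{x_0}{3a}+2+N^{7/8}.
\]
So $\nu_{d,T}(B)\leq1/r+O(1/H)$, and the total is at most $1/3+O(1/H)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:omega} for $k=2$]
Let $B\geq K^2$ be a large constant. For $p\leq y=e^Y$ define
\[
	\rho(p)=\frac1{p\gamma(p)},\qquad\gamma(p)=\max\Big(p^{-2/3},\ \frac1B\Big(\frac{\log p}Y\Big)^{1/2}\Big)\leq2^{-2/3},
\]
and extend $\gamma$ completely multiplicatively. By Mertens' estimate $\E\log d\ll BY$. So we may take $X$ to be an absolute constant times $BY$ with $X\geq2Y$ and $\E\log d\leq X/12$. Choose $Y$ so that $y^2e^{2X}=H$. Then $\eps=y^{-1/4}$ is a fixed negative power of $N$.

Fix a function $g:\R\to[0,1]$ which equals $1$ on $[0,1]$, vanishes outside $[-1,2]$, and satisfies
\[
	g(x)=\int\hat g(u)e^{iux}\,du,\qquad\hat g(u)\ll\exp(-c_2|u|^{2/3})
\]
for some $c_2>0$. For example, convolve $1_{[-1/2,3/2]}$ with the uniform probability measures on all the intervals $[-j^{-3/2}/6,j^{-3/2}/6]$, $j\geq1$.

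Let $M=L/(ye^{2X})$ and $T=dMZ$, where $Z$ has density $ze^{-z}$ on $(0,\infty)$ and is independent of $d$. Let $\omega_L$ be the average of $\nu_{d,T}$ with weight $g(\log d/X)$, conditional on $1/y\leq Z\leq y$. The mean of the weight is between $1/2$ and $1$. Without the conditioning, which changes averages by $O(1/y)$, a uniform point of $[0,T]$ is exponentially distributed with mean $dM$, given $d$. Summing a geometric series gives
\[
	\Psi(v):=-\int_0^\infty\varphi(vt)e^{-t}\,dt=\frac13-\frac z{1+z+z^2},\qquad z=e^{-1/(3|v|)}.
\]
Thus $\Psi$ is nonnegative, decreases with $|v|$, and tends to $1/3$ at $0$. By Lemma~\ref{lem:signed}, to prove~\eqref{eq:goal} it suffices to show that
\[
	V=\E\Big(g\Big(\frac{\log d}X\Big)\frac{\chi(r)}r\Psi(rd\xi M)\Big)
\]
is always at least $-O(\eps)$, and is $\gg\min(q^{1/3},K)/q$ when $\Delta\geq\eps$.

If $q>y$ then $\Delta<\eps$. In this case $\rho(a)\leq a^{-1/3}$ and the divisor bound give
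\[
	|V|\leq\E(1/r)\leq\sum_{a\mid q}\rho(a)a/q\ll q^{-1/4}\leq\eps.
\]
So assume $q\leq y$. The integers $d$ with a given value of $r$ are those of the form $(q/r)a$ with $(a,r)=1$, and for these $rd=qa$. Therefore
\[
	V=\rho(q)\sum_a\P(d=a)\Psi(qa\xi M)S(a),\qquad S(a)=\sum_{r\mid q,\ (r,a)=1}\chi(r)\gamma(r)\,g\Big(\frac{\log(qa/r)}X\Big).
\]
Let $S_0(a)$ be the same sum without the factor $g$. Then $S(a)=S_0(a)$ for $a\leq e^{X/2}$. If $p^v$ is the exact power of $p$ dividing $q$, put $F_p(u)=\sum_{j=0}^v(\chi(p)\gamma(p)p^{-iu/X})^j$. Then $F_p(0)\geq1-\gamma(p)>1/3$, and
\[
	S_0(a)=\prod_{p\mid q,\ p\nmid a}F_p(0),\qquad S(a)=\int\hat g(u)(qa)^{iu/X}\prod_{p\mid q,\ p\nmid a}F_p(u)\,du.
\]

We claim that $S(a)\geq-S_0(a)/4$ for every $a$. We have
\[
	|F_p(u)/F_p(0)-1|\ll\gamma(p)\min(1,|u|\log p/X)\leq\gamma(p)(|u|\log p/Y)^{1/2}.
\]
Since $q\leq y$ has at most $2Y$ prime factors,
\[
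	\sum_{p\mid q}\gamma(p)\Big(\frac{\log p}Y\Big)^{1/2}\leq\frac{\log q}{BY}+O\Big(Y^{-1/2}\sum_{j\leq2Y}j^{-3/5}\Big)\leq\frac2B.
\]
It follows that
\[
	\Big|\frac{S(a)}{S_0(a)}-g\Big(\frac{\log qa}X\Big)\Big|\leq\int|\hat g(u)|\big(e^{O(|u|^{1/2}/B)}-1\big)\,du.
\]
By dominated convergence this is at most $1/4$ once $B$ is large, and the claim follows.

Now put
\[
	\bar S=\E S_0(d)=\prod_{p\mid q}\big(\rho(p)+(1-\rho(p))F_p(0)\big)\geq\prod_{p\mid q}(1-\gamma(p)).
\]
Under the probability distribution $\P(d=a)S_0(a)/\bar S$ the exponents of the primes in $a$ are still independent, and the probability of each positive exponent has been multiplied by at most $3$. So $\log a$ has mean at most $X/4$, and $a\leq e^{X/2}$ with probability at least $1/2$. Let $\Psi_*=\Psi(qe^{X/2}\xi M)$. By the claim and the monotonicity of $\Psi$,
\[
	V\geq\rho(q)\bar S(\Psi_*/2-\Psi_*/8)\geq0.
\]
If $\Delta\geq\eps$ then $qe^{X/2}|\xi|M\leq1/(\eps y)$, so $\Psi_*\geq1/4$. Finally $1-\gamma(p)\geq\gamma(p)^{1/2}$ for $p\geq5$, so
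\[
	q\rho(q)\bar S\gg\gamma(q)^{-1/2}\geq\min(q^{1/3},B^{1/2}).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:weighted}}\label{sec:assembly}

Let $m$ be the integer given by Proposition~\ref{prop:stability} for $\eta=\eta_*$. Put $C=200km$, $\beta=9/10$ and $J=\lfloor\log H/\log C\rfloor$. Let $\lambda\leq1/(8km)$ be small in terms of $m$, and let $K$ be large in terms of $\lambda$. Writing $L_j=C^jL$, define
\[
	\mu_L=\frac1Z\Big(\lambda\omega_L+\sum_{j=0}^J\beta^j\nu_{1,L_j}\Big),
\]
where $Z\in[1,11]$ is chosen to make $\mu_L$ a probability measure.

\begin{lemma}\label{lem:level}
Every clean set $A$ satisfies at least one of the following.
\begin{enumerate}
	\item $\mu_L(A)\leq1/s+\err$.
	\item $A$ has density greater than $1/s+1/m$ in some progression of common difference at most $m$ and length at least $L/m$.
	\item For some $q\leq K^3$, no multiple of $q$ in $[wL/K^3]$ lies in $A$.
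\end{enumerate}
\end{lemma}
\begin{proof}
Assume (2) and (3) fail. Put $e_j=\nu_{1,L_j}(A)-1/s$, so that $e_j\leq1/m$. If $e_j<-1/m$ for all $j\leq J$, then (1) holds because $\lambda\leq1/m$. Otherwise let $j_1\leq J$ be the largest index with $e_{j_1}\geq-1/m$. Proposition~\ref{prop:stability} applies to $A\cap[L_{j_1}]$. It gives $\theta$ and a centre $\zeta$ such that $u(x)=\theta x-\zeta$, represented in $(-1/2,1/2]$, satisfies $|u(x)|\leq h+\eta_*$ on this set. If $\Delta>K^{-3}$ then $q$ and $|\xi|L$ are less than $K^3$, and (3) would follow from~\eqref{eq:gap}. So $\Delta\leq K^{-3}$.

Let $D=N^{1-1/10k}$. For $j\leq j_1$, let $\eta_j\leq\eta_*$ be the least $\eta\geq0$ such that at most $2D$ elements $x\in A\cap[L_j]$ have $|u(x)|>h+\eta$. Put $t_j=\min(\eta_j,1/m)$ for $j\leq j_1$, and $t_j=1/m$ for $j>j_1$. The sequence $(t_j)$ is nondecreasing, and $\eta_j\leq mt_j$. Lemma~\ref{lem:equi} and the bound $e_j\leq1/m$ give
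\begin{equation}\label{eq:crude}
	e_j\leq2t_j+\Delta+O(1/H).
\end{equation}
We claim that if $j\geq1$ and $t_{j-1}>0$ then
\begin{equation}\label{eq:matching}
	e_j\leq-t_{j-1}/2+t_j/100+2\Delta+O(1/H).
\end{equation}

This is clear for $j>j_1$, so let $j\leq j_1$. More than $2D$ elements $x\in A\cap[L_{j-1}]$ have $|u(x)|\geq h+\eta_{j-1}$. After negating $\theta$ and $\zeta$ if necessary, more than $D$ of them have $u(x)>0$. The set $A$ contains at most $N^{k-1/8}$ solutions. By averaging, we may choose $y_1,\dots,y_{k-1}$ among these elements so that their sum $\sigma$ satisfies
\[
	|A\cap(A-\sigma)|\leq N^{k-1/8}/D^{k-1}\leq N^{39/40}.
\]
We have $\sigma\leq kL_j/C$. Write $\sum u(y_i)=(k-1)h+\eta'$, so that $\eta_{j-1}\leq\eta'\leq(k-1)\eta_*$. Since $\zeta$ is a centre and $(k+1)h=1/2$,
\[
	u(x+\sigma)\equiv u(x)-2h+\eta'\pmod1.
\]
So translation by $\sigma$ takes the integers with $u(x)\in I_+$ to integers with $u(x)\in I_-$, where
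\[
	I_+=[h-\eta_j-\eta',\,h+\eta_j],\qquad I_-=[-h-\eta_j,\,-h+\eta_j+\eta'].
\]
These are disjoint subarcs of $I=[-h-\eta_j,h+\eta_j]$, because $k\eta_*<h$. The pairs $\{x,x+\sigma\}$ with $x\leq L_j-\sigma$ and $u(x)\in I_+$ are therefore disjoint, and all but $N^{39/40}$ of them contain an integer outside $A$. Apply Lemma~\ref{lem:equi} to $I$ with $T=L_j$, and to $I_+$ with $T=L_j-\sigma\geq L$. We obtain
\begin{align*}
	e_j&\leq2\eta_j-(1-\sigma/L_j)(2\eta_j+\eta')+2\Delta+O(1/H)\\
	&\leq2k\eta_j/C-\eta_{j-1}/2+2\Delta+O(1/H),
\end{align*}
which gives~\eqref{eq:matching}.

Let $j_0$ be the first index with $t_{j_0}>0$. Use~\eqref{eq:crude} for $j\leq j_0$ and~\eqref{eq:matching} for $j>j_0$. As $\beta/2-1/100=0.44$ and $\beta^J=\err$,
\[
	\sum_{j=0}^J\beta^je_j\leq2\beta^{j_0}t_{j_0}-0.44\sum_{j=j_0}^J\beta^jt_j+O(\Delta)+\err\leq-t_0+O(\Delta)+\err.
\]
The last step holds because $\sum_{j=j_0}^J\beta^jt_j\geq10\beta^{j_0}t_{j_0}-O(\beta^J)$, and $t_0=0$ unless $j_0=0$. If there is no such $j_0$, the same final bound follows from~\eqref{eq:crude} alone.

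After deleting at most $2D$ elements of $A$ we may apply Proposition~\ref{prop:omega} with $\eta=\eta_0\leq mt_0$. Since $\Delta\leq K^{-3}$, altogether
\[
	Z(\mu_L(A)-1/s)\leq(O(\lambda m)-1)t_0+(O(1)-\lambda c_0K)\Delta+\err.
\]
By the choice of $\lambda$ and $K$ this is at most $\err$.
\end{proof}

To dispose of alternatives (2) and (3) we average over dilates of $\mu_L$, as in the contraction arguments of~\cite{EGM,eberhard}.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Put $\delta=1/2m$. Choose a constant $J_0$ with $\sum_{j>J_0}\beta^j\leq1/(8km)$, and put $R=kC^{J_0}$. Let $m'$ be given by Proposition~\ref{prop:deficiency} for these $\delta$ and $R$. Let $Q$ be the factorial of a constant which is large in terms of $m$, $m'$, $R$ and $K$.

Let $\ell_0$ be the largest power of $Q$ not exceeding $N/H^2$, and put $\ell_i=\ell_0/Q^{3i}$ and $I=\lfloor\log H/(10\log Q)\rfloor$. For $0\leq i\leq I$ the integer $L^{(i)}=\ell_i/R$ lies in $[N/H^3,N/H^2]$. Let $\mu_i$ be the image of $\mu_{L^{(i)}}$ under $x\mapsto Qx$ applied $i$ times; it is supported in $[N]$. For a constant $\beta_1<1$ close to $1$, let $\mu$ be the probability measure proportional to $\sum_{i=0}^I\beta_1^i\mu_i$. Its atoms are at most $2H^5/N\leq N^{-49/50}$.

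Suppose $A$ contains at most $N^{k-1/4}$ solutions. We can make it clean by deleting $O(N^{7/8})$ elements, of total measure $\err$. So assume $A$ is clean, and let $A_i=\{x:Q^ix\in A\}$, which is also clean. Call $i$ \emph{deficient} if $A_i$ has density at most $1/s-\delta/k$ in $[C^jL^{(i)}]$ for all $j\leq J_0$. The choices of $\lambda$ and $J_0$ ensure that in this case $\mu_i(A)\leq1/s-c'$, where $c'=1/(44km)$.

Apply Lemma~\ref{lem:level} to each $A_i$ with $L=L^{(i)}$. If (1) always holds we are done. Otherwise let $i_0$ be the first index at which it fails. We claim that all but at most $2m'$ of the indices $i>i_0$ are deficient. If (3) holds at $i_0$, then $A_i\cap[\ell_i]$ is empty for all $i>i_0$, since $Q$ is large and divisible by $q$.

Suppose instead that (2) holds at $i_0$. Let $\alpha_i$ be the largest density of $A$ in a progression of difference $Q^i$ and length $\ell_i$. Such a progression splits exactly into progressions of difference $Q^{i+1}$ and length $\ell_{i+1}$, so $\alpha_i\leq\alpha_{i+1}$. More generally, if $v\mid Q$, then any progression of difference $vQ^i$ splits in this way with at most $Q\ell_{i+1}=\ell_i/Q^2$ elements left over. Hence (2) implies that $\alpha_i\geq1/s+\delta$ for all $i>i_0$.

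For all but at most $2m'$ indices we have $\alpha_{i+1}\leq\alpha_i+1/2m'$. Take such an $i>i_0$, and a progression $a+Q^i\cdot[\ell_i]$ in which $A$ has density $\alpha_i$. Let $P=\{x\in[\ell_i]:a+Q^ix\in A\}$. By the same splitting, $P$ has density at most $\alpha_i+1/m'$ in every $m'$-large progression. If $i$ were not deficient, Proposition~\ref{prop:deficiency} would apply to $P$ and $B=A_i\cap[C^jL^{(i)}]$ for some $j\leq J_0$. It would give $\ell_i^k/m'>N^{k-1/8}$ solutions in $A$, which is impossible. This proves the claim.

It follows that
\begin{align*}
	\sum_{i=0}^I\beta_1^i(\mu_i(A)-1/s)&\leq\err+(1+4m')\beta_1^{i_0}-c'\sum_{i_0<i\leq I}\beta_1^i\\
	&\leq\err+\beta_1^{i_0}\Big(1+4m'-\frac{c'\beta_1}{1-\beta_1}\Big)+\frac{\beta_1^I}{1-\beta_1}.
\end{align*}
Choose $\beta_1$ so that the bracket is negative. Since $I$ is at least a positive constant times $\log N$, the last term is $\err$.
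\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Let $U=(1/s,1-1/s)\subset\T$. A point $v$ satisfies $(k-1)v\in U$ exactly when it is at distance less than $h$ from one of the $k-1$ centres. So for any $\theta$, the set $\{a\in A:\theta a\in U\}$ is a union of $k-1$ sets which are $k$-sum-free.

Let $q$ be coprime to $s$, and let $j$ be uniform modulo $q$. Writing $r=r(a,q)=q/(q,a)$, we have
\[
	\P(aj/q\in U)=\frac{r-1-2\lfloor r/s\rfloor}r=\frac{k-1}s+\frac{\psi(r)}r,\qquad\psi(r)=2\{r/s\}-1.
\]
It therefore suffices to find $q$ for which the average of $\psi(r)/r$ over $a\in A$ is at least $N^{-O(1/\log\log N)}$.

On $(\Z/s\Z)^\times$ expand $\psi=\sum c_\chi\chi$ in Dirichlet characters. As $\psi$ is odd, the principal character does not appear. If only real characters appeared then $\psi(g^2)=\psi(1)$, and hence $g^2=1$, for every unit $g$. This would force $s\mid24$. So $c_{\chi_0}\neq0$ for some non-real $\chi_0$. For $t>0$ and each unit $g$ put
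\[
	t_g=t\big(1+\operatorname{Re}(e^{i\pi/4}\overline{\chi_0}(g))\big)\in[0,2t],
\]
and let $\lambda_\chi$ be the mean of $t_g\chi(g)$ over the units. For nonprincipal $\chi$ this is $te^{i\pi/4}/2$ if $\chi=\chi_0$, the complex conjugate if $\chi=\overline{\chi_0}$, and zero otherwise. Hence
\[
	F:=\sum_\chi c_\chi e^{\lambda_\chi}=2\operatorname{Re}\big(c_{\chi_0}\exp(te^{i\pi/4}/2)\big)+O(1).
\]
The main term oscillates with unbounded amplitude, so we may fix $t=t(k)$ with $F>0$.

Let $y=N^{1/\log\log N}$. For primes $\log N<p\leq y$ put $\tau_p=t_{p\bmod s}/\log\log N\leq1$, and for all other primes put $\tau_p=0$. Let $W(q)=\prod_{p\mid q}\tau_p$ for squarefree $q$, and $W(q)=0$ otherwise. For $a\leq N$ put $Z_a=\prod_{p\mid a}(1+\tau_p)\geq1$. The primes $p>\log N$ dividing $a$ have $\sum1/p=o(1)$. So Mertens' theorem in progressions gives, uniformly in $a$,
\[
	\sum_qW(q)\frac{\psi(r)}r=Z_a\sum_\chi c_\chi\prod_{p\nmid a}\Big(1+\frac{\tau_p\chi(p)}p\Big)=Z_a(F+o(1)).
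\]

We truncate this sum by Rankin's trick. Let $\vartheta=1/\log y$, and note that $p^\vartheta-1\leq2\vartheta\log p$ for $p\leq y$. For any $D>0$,
\[
	\sum_{q>y^D}\frac{W(q)}r\leq e^{-D}\prod_{p\mid a}(1+\tau_pp^\vartheta)\prod_p\Big(1+\frac{e\tau_p}p\Big)\ll e^{-D}Z_a\exp\Big(\frac{4t\vartheta\log a}{\log\log N}\Big)\ll e^{-D}Z_a.
\]
Taking $D$ large in terms of $k$, we get $\sum_{q\leq y^D}W(q)\psi(r)/r\geq F/2$ for every $a\leq N$. Now average over $a\in A$. Since $0\leq W\leq1$, for some $q$ the average of $\psi(r)/r$ is at least $F/(2y^D)$. This completes the proof.

\section{Final remarks}

Because of the compactness arguments in Section~\ref{sec:limit}, our proof gives no explicit value for the constant $c$ in Theorem~\ref{thm:main}. The constant in Theorem~\ref{thm:lower} is effective.

We have not determined the order of the excess for arbitrary sets of $n$ positive integers. For $k=2$ it now lies between a constant times $\sqrt{\log n}$ and $n^{1-c}$. When $k+1\nmid24$, Theorem~\ref{thm:lower} shows that a set with excess at most $n^{1-c}$ must contain an element as large as $n^{c'\log\log n}$, for some $c'=c'(c,k)>0$, but we do not know whether such sets exist. For the remaining values $k=3,5,7,11,23$ we do not know whether a power saving is possible even with elements of polynomial size.

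\end{document}
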